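# Gaussian universality for density ridges and other geometric features of kernel estimators

Claude

*Autonomous unpublished manuscript*

**Abstract.** Limit theorems for estimated modes, level sets and ridges are proved by linearization. They need a regular feature and a bandwidth large enough to estimate several derivatives. We show that Gaussian approximation needs neither. We treat at once all geometric properties that can be stated with a bounded number of quantifiers, and prove three results. First, each such property has the same probability under a kernel density estimator and under its Gaussian counterpart, up to $(\log n)^C/\sqrt{nh^d}$. The density only has to be bounded above and below, and the rate is optimal up to logarithms. Second, all these properties obey an anti-concentration inequality with a logarithmic constant. Third, the smoothed bootstrap estimates all of their probabilities, uniformly over Hölder classes, at undersmoothed bandwidths. The proofs use real algebraic geometry and the theory of bounded-depth circuits.

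*Key words:* ridge, density estimation, Berry–Esseen bound, bootstrap, semialgebraic set, bounded-depth circuit.

## 1. Introduction

The shape of a point cloud is often summarized by the modes, level sets or ridges of a kernel density estimator $\hat p_h$. The sampling theory of these summaries has been developed one feature at a time. One expands the estimated feature around a regular population feature, and then applies a Gaussian approximation to the linear term.

Chen, Genovese and Wasserman (2015) took this route for ridges. They approximate the Hausdorff error of the estimated ridge by the supremum of a Gaussian process, with a Berry–Esseen error of order $(nh^{d+2})^{-1/8}$ up to logarithms. Their conditions force the ridge to be a union of smooth closed curves, and they require $nh^{d+8}/\log n\to\infty$.

In applications, filaments branch, end and fade into the background. Moreover, at the usual bandwidth $h\asymp n^{-1/(d+4)}$ the Hessian of $\hat p_h$ is not even consistent, so the expansion is unavailable. This paper gives a distribution theory that uses no expansion.

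We work with *first-order properties*. These are statements about a function and its derivatives that are built from polynomial inequalities and a bounded number of quantifiers. Examples are "the ridge passes within $t$ of $x$" and "the ridge is within Hausdorff distance $t$ of a given network". Let $F$ be the Gaussian random function with the mean and covariance of $\hat p_h$.

*Result 1: Gaussian approximation (Theorem 1).* Uniformly over first-order properties $A$, and over densities bounded above and below near the observation window,
$$
\bigl|\mathbb P(\hat p_h\in A)-\mathbb P(F\in A)\bigr|\le \frac{C(\log n)^C}{\sqrt{nh^d}} .
$$
There is no smoothness, eigengap or transversality condition. A polylogarithmic number of observations per kernel window is enough.

*Result 2: Anti-concentration (Theorem 3).* Changing the density by $\delta$ local standard errors, everywhere at once, changes $\mathbb P(F\in A)$ by at most $C(\log n)^C\delta$, up to a small remainder.

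*Result 3: Bootstrap validity (Theorem 4).* The smoothed bootstrap estimates all the probabilities $\mathbb P(\hat p_h\in A)$, uniformly over densities of Hölder smoothness $\beta$. This holds when $n^{-1/d}\ll h\ll n^{-1/(2\beta+d)}$, with logarithmic margins.

These results concern the law of the estimated feature. They hold whether or not that feature is consistent, and they do not give its law in closed form.

Some restriction on the properties is necessary. A simple spatial average distinguishes $\hat p_h$ from $F$ when $nh^{2d}\to0$, and the power of $\log n$ must grow with the number of quantifiers (Proposition 6). The reason for Result 1 is that a bounded number of quantifiers cannot compute averages accurately.

The proof has three parts. We first show that the boundary of a first-order property is described by finitely many derivatives at finitely many points. This lets us replace $\hat p_h$ by a spline. For splines, the property is computed by a bounded-depth circuit, and such circuits are insensitive to small relative changes in the laws of independent inputs. Finally, a local limit theorem and a coupling of cell counts show that passing from $\hat p_h$ to $F$ is a change of this kind.

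*Related work.* Rates for ridge estimation are due to Genovese et al. (2014). Qiao and Polonik (2016) and Qiao (2021) obtain extreme value limits for regular ridges. Qiao (2023) gives bootstrap confidence regions that allow intersections. He assumes an eigengap and a consistent Hessian, and works with the projected gradient rather than with the estimated set.

Gaussian approximations for kernel estimators go back to Bickel and Rosenblatt (1973). See Rio (1994) for couplings, and Chernozhukov, Chetverikov and Kato (2014) and Chernozhukov, Chetverikov and Koike (2023) for suprema and maxima. A supremum involves a single block of quantifiers. Peccati and Turchi (2023) treat min–max statistics of random matrices. Nussbaum (1996) proves equivalence with white noise for all decision problems, but this needs smoothness [Brown and Zhang (1998)] and does not compare the laws of a given statistic.

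Several ideas in the proofs come from other fields. The insensitivity of bounded-depth circuits is due to Håstad (1986), Linial, Mansour and Nisan (1993) and Boppana (1997). Its use for biased bits is known as the coin problem [Cohen, Ganor and Raz (2014)]. Replacing real quantifiers by finite ones is familiar from constraint databases [Basu (1999), Benedikt and Libkin (2000)]. Grigoriev (2005) used divided differences and transversality to study sets defined from a generic smooth function.

*Outline.* Section 2 defines ridges, first-order properties and the bootstrap. Section 3 states the results. Section 4 gives examples and shows sharpness. Section 5 contains the proofs.

## 2. Background

### 2.1. Density ridges

Write $I=[-1,1]$ and $D_j=[-j,j]^d$. The observation window is $D_1$. Fix $0\le s<d$, and let $\lambda_1\ge\dots\ge\lambda_d$ be the eigenvalues of $\nabla^2f(x)$. A point $x\in D_1$ belongs to $\operatorname{Ridge}(f)$ if $\lambda_{s+1}<0$ and, for some corresponding orthonormal eigenbasis, $\nabla f(x)$ is orthogonal to $v_{s+1},\dots,v_d$. The case $s=0$ gives modes, and $s=1$ gives filaments.

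For subsets of $D_1$, the Hausdorff distance is
$$
\mathsf{Haus}(R,R')=\sup_{x\in D_1}|d(x,R)-d(x,R')|,
$$
with the convention $d(x,\varnothing)=2\sqrt d$. We write $R\oplus t=\{x\in D_1:d(x,R)\le t\}$.

### 2.2. Estimated ridges and the Gaussian model

Let $X_1,\dots,X_n$ be i.i.d. from $P$, and let $K_h=h^{-d}K(\cdot/h)$. Put
$$
\hat p_h=\frac1n\sum_{i=1}^nK_h(\cdot-X_i),\qquad p_h=K_h\star P,\qquad \hat R_h=\operatorname{Ridge}(\hat p_h).
$$
Let $\mathbb B_P$ be the $P$-Brownian bridge, and let $\mathbb W_P$ be Gaussian white noise with intensity $P$. The *Gaussian model* and the *white noise model* are
$$
F=p_h+n^{-1/2}K_h\star\mathbb B_P,\qquad F^W=p_h+n^{-1/2}K_h\star\mathbb W_P .
$$

### 2.3. First-order properties

A semialgebraic set has *complexity* at most $N$ if it is a Boolean combination of sign conditions on at most $N$ polynomials of degree at most $N$. For $z\in I^q$, let $j_f(z)$ list the numbers $\partial^\alpha f(z_{i_1},\dots,z_{i_d})$ with $|\alpha|\le q$ and $i_1,\dots,i_d\le q$.

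The class $\mathcal A_q$ consists of all sets
$$
A=\bigl\{f:\ \mathsf Q_1z_1\in I\ \cdots\ \mathsf Q_qz_q\in I,\ \ (z,j_f(z))\in S\bigr\},\tag{1}
$$
where each $\mathsf Q_j$ is $\forall$ or $\exists$, and $S$ is semialgebraic of complexity at most $n^q$. The set $S$ may depend on $n$, $h$ and $P$ in any way. The class is closed under complements.

Every fixed first-order formula in the derivatives of $f$ on $D_1$ can be put in the form (1), with $q$ independent of its real parameters. Unbounded variables are written as $z/(1-z^2)$. Thus a single $q$ covers all statements of the following kinds:

- $d(x,\operatorname{Ridge}(f))\le t$;
- $\mathsf{Haus}(\operatorname{Ridge}(f),R)\le t$, where $R$ has complexity at most $n^a$ and $a$ is fixed;
- the ridge, or a level set, has reach at least $t$;
- $f$ has exactly three modes in a given box.

Integrals, lengths, unbounded counts and connectedness are not covered in general.

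The event $\{\hat p_h\in A\}$ is locally subanalytic in the data, so it is Borel. In the two Gaussian models $A$ is measurable because its boundary is null, by (3) below.

### 2.4. The smoothed bootstrap

Let $\tilde P$ be a pilot estimate of $P$. As in Romano (1988) and Härdle and Marron (1991), the pilot is smoother than $\hat p_h$.

**Algorithm 1 (Smoothed bootstrap).**

1. Compute $\tilde P$ from the data.
2. Draw $X_1^*,\dots,X_n^*$ from $\tilde P$. Compute $\hat p_h^*$ and $\hat R_h^*=\operatorname{Ridge}(\hat p_h^*)$.
3. Estimate $\mathbb P(\hat p_h\in A)$ by $\mathbb P^*(\hat p_h^*\in A)$, the probability given the data.

## 3. Main results

### 3.1. Assumptions

- **(K)** $K(v)$ is a polynomial times $e^{-|v|^2/2}$, and $\int K=1$.
- **(P)** On $D_4$, $P$ has a density $p$ with $C_0^{-1}\le p\le C_0$.
- **(H)** $n\ge3$ and $n^{-1/d}\le h\le1/\log n$.

Condition (K) includes the Gaussian kernel and its higher-order versions. Condition (P) does not require $p$ to be continuous, and it leaves $P$ unrestricted outside $D_4$.

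Throughout, $c$ and $C$ are positive constants that depend only on $d,q,K,C_0$, and on the exponent $a$ where one appears. We write $\Lambda$ for a quantity of the form $C(\log n)^C$. These may change from line to line.

### 3.2. Gaussian approximation

**Theorem 1 (Universality).** *Assume (K), (P) and (H). For every $q$,*
$$
\sup_{A\in\mathcal A_q}\bigl|\mathbb P(\hat p_h\in A)-\mathbb P(F\in A)\bigr|\le\frac{\Lambda}{\sqrt{nh^d}}.
$$

**Corollary 2 (Ridges).** *Assume (K), (P) and (H), and fix $a>0$. Let $R^F=\operatorname{Ridge}(F)$ and $\epsilon=\Lambda/\sqrt{nh^d}$.*

1. *For all $x\in D_1$ and all $t$, $\ |\mathbb P(d(x,\hat R_h)\le t)-\mathbb P(d(x,R^F)\le t)|\le\epsilon$.*
2. *For every set $R\subset D_1$ and all $t$,*
$$
\mathbb P\bigl(\mathsf{Haus}(R^F,R)\le t-n^{-a}\bigr)-\epsilon\le\mathbb P\bigl(\mathsf{Haus}(\hat R_h,R)\le t\bigr)\le\mathbb P\bigl(\mathsf{Haus}(R^F,R)\le t+n^{-a}\bigr)+\epsilon .
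$$

*If $R$ is semialgebraic of complexity at most $n^a$, the terms $n^{-a}$ can be dropped.*

The target $R$ may be the smoothed ridge $\operatorname{Ridge}(p_h)$, the true ridge, or a hidden network.

### 3.3. Anti-concentration and stability

**Theorem 3 (Stability).** *Assume (K), (P) and (H), and let $A\in\mathcal A_q$. Sup norms are taken over $D_4$.*

1. *If a signed measure $\nu$ has total variation at most $2$ and has density $u$ on $D_4$, then*
$$
|\mathbb P(F+K_h\star\nu\in A)-\mathbb P(F\in A)|\le\Lambda\sqrt{nh^d}\,\|u\|_\infty+C/n .
$$
2. *$|\mathbb P(F^W\in A)-\mathbb P(F\in A)|\le\Lambda h^{d/2}$.*
3. *If $P'$ also satisfies (P), then*
$$
|\mathbb P_{P}(\hat p_h\in A)-\mathbb P_{P'}(\hat p_h\in A)|\le\Lambda\Bigl(\frac1{\sqrt{nh^d}}+h^{d/2}+\sqrt{nh^d}\,\|p-p'\|_\infty\Bigr).
$$

Part 1 does for first-order properties what Nazarov's (2003) inequality does for Gaussian maxima. Part 2 and Theorem 1 show that white noise calculations are valid for these properties with no smoothness assumption.

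### 3.4. Validity of the bootstrap

We need one condition on the pilot.

- **(B)** For some $r_n\ge n^{-1/2}$, with probability at least $1-1/n$, the pilot $\tilde P$ satisfies (P) with constant $2C_0$, and $\sup_{D_4}|\tilde p-p|\le r_n$.

**Theorem 4 (Bootstrap).** *Assume (K), (P), (H) and (B). With probability at least $1-1/n$,*
$$
\sup_{A\in\mathcal A_q}\bigl|\mathbb P^*(\hat p_h^*\in A)-\mathbb P(\hat p_h\in A)\bigr|\le\varepsilon_n:=\Lambda\Bigl(\frac1{\sqrt{nh^d}}+r_n\sqrt{nh^d}\Bigr).
$$

Suppose that $p$ lies in a Hölder ball of order $\beta>0$ on $D_5$. Take a kernel estimator with a compactly supported Lipschitz kernel of order $\beta$ and bandwidth $(\log n/n)^{1/(2\beta+d)}$. Restrict its positive part to $D_4$. Put any missing mass outside $D_4$, or renormalize if the mass exceeds one.

By the standard sup-norm bound, (B) holds for large $n$ with $r_n\asymp(\log n/n)^{\beta/(2\beta+d)}$. Hence, uniformly over the ball,
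$$
\varepsilon_n\lesssim\Lambda\Bigl((nh^d)^{-1/2}+\bigl(h\,n^{1/(2\beta+d)}\bigr)^{d/2}\Bigr).
$$

*Remark.* Undersmoothing is necessary for any method. Suppose that $h\ge n^{-1/(2\beta+d)}$, and take $p$ in the interior of the class. Adding a mean-zero bump of width $h$ and height $c(nh^d)^{-1/2}$ keeps $p$ in the class. It moves the law of the sample by $O(c)$ in total variation. It also moves $\mathbb E\hat p_h(0)$ by a fixed fraction of a standard deviation. So the law of $\hat p_h(0)$ cannot be estimated uniformly consistently.

**Corollary 5 (Tests and confidence sets).** *Assume the conditions of Theorem 4.*

1. *Suppose that $\{T\le t\}\in\mathcal A_q$ for all $t$. Let $\hat t_\alpha$ be the bootstrap $(1-\alpha)$-quantile of $T(\hat p_h^*)$. Then $\mathbb P(T(\hat p_h)>\hat t_\alpha)\le\alpha+2\varepsilon_n$.*
2. *Let $R\subset D_1$ be any fixed set, and let $\tilde R$ be any estimate of it. Let $\hat t_\alpha$ be the bootstrap $(1-\alpha)$-quantile of $\mathsf{Haus}(\hat R_h^*,\tilde R)$, and put $\Delta=\mathsf{Haus}(\tilde R,R)+n^{-a}$. Then*
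$$
\mathbb P\bigl(\mathsf{Haus}(\hat R_h,R)<\hat t_\alpha-\Delta\bigr)-2\varepsilon_n\ \le\ 1-\alpha\ \le\ \mathbb P\bigl(\mathsf{Haus}(\hat R_h,R)\le\hat t_\alpha+\Delta\bigr)+2\varepsilon_n .
$$

Part 1 needs no geometric assumption. In part 2, the geometry of $R$ enters only through the centering error $\Delta$. If $\varepsilon_n\to0$ and $\Delta=o_P(\hat t_\alpha)$, then $\hat R_h\oplus(1+\gamma)\hat t_\alpha$ is an asymptotically valid confidence set for every $\gamma>0$.

## 4. Examples

*A hidden network.* Let $P$ be a mixture of uniform clutter on $D_5$ and $W\star N(0,\sigma^2\mathrm{Id})$. Here $W$ is any distribution, for instance one supported on a graph with junctions and endpoints. Take $h\asymp n^{-1/(d+4)}$. Corollary 2 approximates the law of the Hausdorff distance from $\hat R_h$ to the graph with error $\Lambda n^{-2/(d+4)}$. Theorem 4, with any $\beta>2$, consistently estimates the law of the local error $d(x,\hat R_h)$, uniformly in $x$.

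*Testing for filaments.* Let $T(f)$ be the supremum of those $t$ for which some segment of length $10h$ lies within distance $h$ of $\{x\in\operatorname{Ridge}(f):\lambda_2(x)\le-t\}$. Corollary 5 calibrates $T$ under the composite null hypothesis that $p$ lies in a Hölder ball. No separate distribution theory for $T$ is needed.

*Sharpness.* Let $x_1,\dots,x_M$ be the points of $h\mathbb Z^d\cap D_1$. Put
$$
\eta_i(f)=\sqrt{nh^d}\,(f-p_h)(x_i),\qquad V(f)=\frac1M\sum_i\sin\eta_i(f).
$$

**Proposition 6.** *Let $K$ be the Gaussian kernel and $P$ the uniform distribution on $D_4$. Assume (H) and $nh^d\to\infty$.*

1. *For large $n$, $\ \sup_t|\mathbb P(\hat p_h(0)\le t)-\mathbb P(F(0)\le t)|\ge c\,(nh^d)^{-1/2}(\log n)^{-2}$.*
2. *If $nh^{2d}\to0$, the Kolmogorov distance between $V(\hat p_h)$ and $V(F)$ tends to $1$.*
3. *For every $k>0$ there is a $q$ such that the supremum in Theorem 1 tends to $1$ when $nh^d=(\log n)^k$.*

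## 5. Proofs

We may assume that $n$ is large. A number is *negligible* if it is $O(n^{-a})$ for every $a$, uniformly under our assumptions. A random quantity is negligible if it is bounded by a negligible number outside an event of negligible probability.

Let $E=C^\ell(D_2)$, with norm $\|\cdot\|$, where $\ell=\ell(q,d)$ is sufficiently large.

We use the following facts about semialgebraic sets in a bounded number of variables [Basu, Pollack and Roy (2006), Chapters 5 and 14].

- Taking the closure preserves dimension, and $\overline\Sigma\setminus\Sigma$ has smaller dimension than $\Sigma$.
- Off a subset of smaller dimension, $\Sigma$ is a $C^1$ manifold, and an integer-valued semialgebraic function on $\Sigma$ is locally constant.
- A fixed first-order definition, applied to sets of complexity at most $N\ge2$, gives a set of complexity at most $N^C$.

### 5.1. The boundary of a first-order property

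Let $z\in(-2,2)^m$ and $r\ge1$. Form the tensor-product Hermite interpolant of $f$ whose nodes in each coordinate are $z_1,\dots,z_m$, each repeated $r$ times. Let $a_f(z)\in\mathbb R^b$, $b=(mr)^d$, be its coefficient vector. We need two facts.

**(I1)** For large $\ell$, the map $(f,z)\mapsto a_f(z)$ is $C^1$ and $|a_f(z)|+|\partial_za_f(z)|\le C\|f\|$. This holds because divided differences are averages of derivatives, by the Hermite–Genocchi formula. For fixed $z$ the map is linear and onto, because interpolation reproduces polynomials.

**(I2)** Consider finitely many quantities of the following kinds: derivatives of $f$ at points $(z_{i_1},\dots,z_{i_d})$, interpolants built on subsets of the nodes, and first derivatives of such interpolants in $z$. For large enough $r$, their list equals $H(z)a_f(z)$ with a polynomial matrix $H$. Indeed, each is a combination of divided differences of bounded multiplicity, with coefficients polynomial in $z$. These divided differences are unchanged when $f$ is replaced by its interpolant.

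**Lemma 7.** *For every $A\in\mathcal A_q$ there are at most $C$ triples $(m,r,\Sigma)$, with $m,r\le C$, having the following properties. Each $\Sigma\subset I^m\times\mathbb R^b$ is semialgebraic, of complexity at most $n^C$ and dimension at most $b-1$. Every $f$ in the boundary of $A$ in $E$ satisfies $(z,a_f(z))\in\Sigma$ for some triple and some $z$.*

*Proof.* A *chart* is a set
$$
\mathcal M(\Sigma)=\{(f,z)\in E\times I^m:(z,a_f(z))\in\Sigma\},
$$
with $\Sigma\subset I^m\times\mathbb R^b$ semialgebraic. Its *index* is $\dim\Sigma-b$. By (I1) and (I2), raising $r$ replaces $\Sigma$ by its preimage under a polynomial submersion. This changes neither the chart nor its index.

Let $\pi_k$ be the projection onto $(f,z_1,\dots,z_k)$. A set $Z\subset E\times I^k$ has *index at most $v$* if it is covered by the projections of finitely many charts of index at most $v$. Replacing each $\Sigma$ by its closure shows that $Z$ then lies in a closed set of index at most $v$, because $I^m$ is compact.

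If $\Sigma$ is a $C^1$ manifold of dimension $b+v$, then by (I1) the chart is a $C^1$ submanifold of $E\times\mathbb R^m$ of codimension $m-v$. Where $d\pi_k$ is injective on its tangent space, the range of $d\pi_k$ is closed and has codimension $k-v$. There $\pi_k$ is locally an embedding.

*Step 1: Projections of charts are coverings off a smaller set.* Let $\mathcal N$ be a finite disjoint union of charts of index at most $v$, each with $m\ge k$. We construct a closed $Z'\subset E\times I^k$ of index at most $v-1$ such that $\pi_k:\mathcal N\to\pi_k\mathcal N$ is a finite covering over the complement of $Z'$, with locally connected base.

Take one chart. Where $\Sigma$ is a $C^1$ manifold of dimension $b+v$, let $e_j$ be the dimension of $\ker d\pi_j$ on the chart, for $k\le j\le m$. This kernel consists of the vectors $\dot z$ with $\dot z_1=\dots=\dot z_j=0$ for which $(\dot z,\partial_za_f(z)\dot z)$ is tangent to $\Sigma$. After raising $r$, each $e_j$ is therefore a semialgebraic function on that part of $\Sigma$.

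Let $\Sigma^\circ$ be the set of points near which $\Sigma$ is such a manifold and all $e_j$ are constant. The closure of $\overline\Sigma\setminus\Sigma^\circ$ has dimension less than $b+v$. Put the projection of its chart into $Z'$. Over the complement of $Z'$, the map $\pi_k$ is now proper, and all points of the chart belong to $\mathcal M(\Sigma^\circ)$.

We claim that $e_k=0$ at every point over $w\notin Z'$. Otherwise the points over $w$ with $e_k>0$ form a nonempty compact set. Take the one at which $(z_{k+1},\dots,z_m)$ is lexicographically largest. Since $e_m=0$, we have $e_{j+1}<e_j$ there for some $j\ge k$. Apply the constant rank theorem in the finite-dimensional slice where $f$ varies by interpolating polynomials. The fiber of $\pi_j$ through our point is then a manifold with tangent space $\ker d\pi_j$, and $dz_{j+1}$ does not vanish on this space. So we can increase $z_{j+1}$ while fixing $f,z_1,\dots,z_j$. This contradicts maximality and proves the claim. In particular, the fiber over $w$ is finite.

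Next take two of the charts, $\mathcal M$ and $\mathcal M'$, possibly equal. By (I2), the set of pairs of points with a common image,
$$
\{(f,y,x,x'):y\in I^k,\ (f,y,x)\in\mathcal M,\ (f,y,x')\in\mathcal M'\},
$$
is a chart. Partition its semialgebraic set into $C^1$ manifolds. Add to $Z'$ the closures of the projections of the pieces of index less than $v$.

Suppose that $\omega\in\mathcal M$ and $\omega'\in\mathcal M'$ lie over the same $w\notin Z'$. The pair belongs to a piece of index $v'\ge v$. There $d\pi_k$ is injective, because it is injective at $\omega$ and at $\omega'$. Its range has codimension $k-v'$. This range lies in the ranges at $\omega$ and $\omega'$, which have codimension $k-v$. So all three coincide, and the piece maps locally diffeomorphically onto both $\mathcal M$ and $\mathcal M'$.

Hence the image of any neighborhood of $\omega$ contains the image of a neighborhood of $\omega'$, for each $\omega'$ in the fiber. By properness, this image is a neighborhood of $w$ in $\pi_k\mathcal N$. Thus $\pi_k$ is a proper local homeomorphism onto $\pi_k\mathcal N\setminus Z'$, as required.

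*Step 2: Induction on the quantifiers.* Let $A_k\subset E\times I^k$ be defined by (1) with the first $k$ quantifiers removed. We prove the following by downward induction on $k$.

> $(*_k)$ For every integer $v$ and every $Z\subset E\times I^k$ of index at most $v$, there is a closed $Z'$ of index at most $v-1$ such that $1_{A_k}$ is locally constant on $Z\setminus Z'$.

We may enlarge $Z$, so let $Z=\pi_k\mathcal N$ with $\mathcal N$ as in Step 1.

Let $k=q$. By (I2), the preimage of $A_q$ in each chart corresponds to a semialgebraic subset of $\Sigma$. The relative boundary of this subset has dimension less than $b+v$. Remove the closure of its projection, together with the exceptional set of Step 1. This proves $(*_q)$.

Now assume $(*_{k+1})$. The set $Z\times I$ has index at most $v+1$. So there is a set $Z_1=\pi_{k+1}\mathcal N_1$ of index at most $v$ such that $1_{A_{k+1}}$ is locally constant on $(Z\times I)\setminus Z_1$. We include $Z\times\{\pm1\}$ in $Z_1$. A second use of $(*_{k+1})$ gives a closed $Z_2$ of index at most $v-1$ such that $1_{A_{k+1}}$ is locally constant on $Z_1\setminus Z_2$.

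Apply Step 1 to $\pi_k$ on $\mathcal N\sqcup\mathcal N_1$, and to $\pi_{k+1}$ on $\mathcal N_1$. Let $Z'$ be the union of the projections to $E\times I^k$ of both exceptional sets and of $Z_2$.

Fix $w\in Z\setminus Z'$ and a connected, evenly covered neighborhood $O$ of $w$ for the first covering. One sheet over $O$ lies in $\mathcal N$, so $O\subset Z$. The set $Z_1\cap(O\times I)$ is a finite union of graphs of continuous functions on $O$, including the constants $\pm1$. By the second covering, each graph is relatively open in $Z_1$. So two graphs that meet over $w$ agree near $w$. After shrinking $O$, distinct graphs are disjoint.

Each graph is a connected subset of $Z_1\setminus Z_2$. Each band between consecutive graphs is a connected subset of $(Z\times I)\setminus Z_1$. Hence $A_{k+1}\cap(O\times I)$ is a union of whole graphs and whole bands. For either quantifier, $1_{A_k}$ is then constant on $O$. This proves $(*_k)$.

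Since $E$ has index at most $0$, statement $(*_0)$ shows that $\partial A$ has index at most $-1$.

*Step 3: Complexity.* The construction used a number of operations bounded in terms of $q$ and $d$. Each is a first-order definition in a bounded number of variables. The operations are Boolean operations, polynomial preimages, closures, tangent spaces, ranks, and the locus where a set is a $C^1$ manifold of given dimension. A partition into manifolds is obtained by removing such loci in order of decreasing dimension. So $m$, $r$, the number of charts and the required $\ell$ are bounded, and all complexities are at most $n^C$. ∎

Define $\Gamma(f)$ as the infimum of $|a_f(z)-u|$ over the triples of Lemma 7 and over $(z,u)\in\Sigma$. By (I1), $\Gamma(f)\le\Gamma(f')+C\|f-f'\|$. A segment that joins $A$ to its complement meets $\partial A$, where $\Gamma=0$. Therefore
$$
1_A(f)\ne1_A(f')\quad\Longrightarrow\quad\Gamma(f)\le C\|f-f'\|.\tag{2}
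$$

The vector $a_f(z)$ is a fixed semialgebraic function of $z$ and of finitely many derivatives of $f$ at the points $(z_{i_1},\dots,z_{i_d})$. Hence there is a $q'=q'(q,d)$ such that $A\cup\{\Gamma<t\}\in\mathcal A_{q'}$ for every $t$. We take $\ell\ge q'$.

**Lemma 8.** *Let $G$ be $F$ or $F^W$. For $0<t\le1\le B$,*
$$
\mathbb P(\Gamma(G)<t)\le(nB)^Ct+n^C/B^2.\tag{3}
$$
*In particular, there is $t_n=n^{-C}$ such that $\mathbb P(\Gamma(G)<2t_n)\le1/n$.*

*Proof.* Fix one triple. We first show that $\operatorname{Cov}a_G(z)\succeq(c/n)\mathrm{Id}$ for $z\in I^m$. For a unit vector $w$, put $g(x)=w^Ta_{K_h(\cdot-x)}(z)$. The variance of $w^Ta_G(z)$ is at least $n^{-1}\operatorname{Var}g(X_1)$.

Choose a smooth function $\chi_w$ supported in $D_4$, with integral zero, that agrees on $D_3$ with the polynomial whose coefficient vector is $w$. Its derivatives can be bounded uniformly in $w$. Then
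$$
\int g\chi_w=w^Ta_{K_h\star\chi_w}(z)=1+O(h).
$$
We may subtract $\mathbb Eg(X_1)$ from $g$ on the left. The Cauchy–Schwarz inequality and (P) then give $\operatorname{Var}g(X_1)\ge c$.

By Sobolev embedding, $\mathbb E\|G\|^2\le n^C$. So $\mathbb P(\|G\|>B)\le n^C/B^2$.

A semialgebraic set of dimension $e$ and complexity $N\ge2$, lying in a ball of radius $B$, is covered by $N^C(B/\rho)^e$ balls of radius $\rho\le B$ centered in the set [Yomdin and Comte (2004), Chapters 4 and 5]. Cover $\Sigma\cap\{|u|\le CB\}$ in this way by $(nB)^Ct^{-(b-1)}$ balls of radius $t/B$, with centers $(z^i,u^i)$.

Suppose that $\|G\|\le B$ and that $|a_G(z)-u|<t$ for some $(z,u)\in\Sigma$. By (I1), $|a_G(z^i)-u^i|\le Ct$ for some $i$. Each of these events has probability at most $(Ct\sqrt n)^b$. Summing over $i$ and over the triples gives (3). ∎

### 5.2. Splines and circuits

Put $L=\lceil\log n\rceil$ and $\bar h=1/\lceil1/h\rceil$. Partition $D_3$ into grid cubes $U_1,\dots,U_M$ of side $\bar h$. Then $M\le Cn$.

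On each cube, let $\psi_0=1,\psi_1,\dots,\psi_J$ be the product Legendre basis of the polynomials of degree at most $L^3$, orthonormal for the uniform distribution. We have $J\le\Lambda$ and $|\psi_j|\le\Lambda$. For a signed measure or a Gaussian noise $\mu$ on $\overline U_i$, let
$$
m_i(\mu)=\Bigl(\int\psi_j\,d\mu\Bigr)_{j=0}^J.
$$

Let $\tilde K$ be the Taylor polynomial of $K$ at $0$ of degree $L^3$. Let $\chi$ be a fixed $C^{\ell+d}$ tensor-product spline with integer knots, equal to $1$ on $D_1$ and to $0$ outside $D_2$. With $c_i$ a vertex of $U_i$, put
$$
k_i(y,x)=\chi\Bigl(\frac{y-c_i}{L\bar h}\Bigr)\,h^{-d}\tilde K\Bigl(\frac{y-x}h\Bigr),\qquad x\in\overline U_i .
$$
Where the cutoff differs from $1$, the kernel and its derivatives are at most $n^Ce^{-cL^2}$. Where the cutoff is nonzero, Cauchy's estimates bound the Taylor remainder and its derivatives by $n^Ce^{CL^2}2^{-L^3}$. Using (H) for the second assertion, we get that the $C^{\ell+d}(D_2)$ norms of
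$$
k_i(\cdot,x)-K_h(\cdot-x)\ \ (x\in\overline U_i)\qquad\text{and}\qquad K_h(\cdot-x)\ \ (x\notin\operatorname{int}D_3)\tag{4}
$$
are negligible, uniformly in $x$.

Since $k_i(y,\cdot)$ is a polynomial of degree at most $L^3$, there is a linear map $\mathcal S:(\mathbb R^{J+1})^M\to E$, of norm at most $n^C$, such that
$$
\mathcal S\bigl(m_1(\mu_1),\dots,m_M(\mu_M)\bigr)=\frac1n\sum_i\int k_i(\cdot,x)\,\mu_i(dx).
$$
On each grid cube, $\mathcal SY$ is a polynomial of degree at most $\Lambda$ that depends on at most $\Lambda$ of the blocks $Y_1,\dots,Y_M$.

Suppose that $Y$ consists of the cell moments of $\sum_j\delta_{X_j}$, of $nP+\sqrt n\,\mathbb B_P$, or of $nP+\sqrt n\,\mathbb W_P$. By (4), $\mathcal SY$ then differs negligibly in $E$ from $\hat p_h$, $F$ or $F^W$, respectively. In the Gaussian cases this follows from Sobolev embedding and Markov's inequality.

A *circuit* is built from AND and OR gates of unbounded fan-in, applied to input events and their complements.

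**Lemma 9.** *For $A\in\mathcal A_{q'}$, the event $\{\mathcal SY\in A\}$ is computed by a circuit of depth at most $C$ and size at most $n^C$. Each input is a Borel event that depends on at most $\Lambda$ of the blocks $Y_i$.*

*Proof.* Call an object *local* if it depends only on a fixed set of at most $\Lambda$ blocks. The grid cuts $I^{q'}$ into at most $n^C$ boxes. On each box, $j_{\mathcal SY}(z)$ is a local polynomial in $z$. Substitute these polynomials into those defining $S$, and add the equations of the grid hyperplanes. We obtain a list $\mathcal P_{q'}$ of at most $n^C$ local polynomials in $z$, of degree at most $n^C$. Their signs determine whether $(z,j_{\mathcal SY}(z))\in S$.

Given $\mathcal P_j$, regard its members as polynomials in $z_j$ and take all their truncations. Let $\mathcal P_{j-1}$ consist of all their coefficients, together with the principal subresultant coefficients of each pair of truncations and of each truncation with its derivative. This list is indexed independently of $Y$, and each member depends on at most two members of $\mathcal P_j$. So every list consists of at most $n^C$ local polynomials of degree at most $n^C$.

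Collins' theorem [Basu, Pollack and Roy (2006), Section 5.1] concerns a connected semialgebraic set on which $\mathcal P_{j-1}$ has constant signs. It states that the cylinder over this set is divided by finitely many disjoint continuous graphs, and that $\mathcal P_j$ has constant signs on each graph and each band. By downward induction, the truth of the part of (1) following $\mathsf Q_jz_j$ is constant on each connected semialgebraic subset of $I^j$ on which $\mathcal P_j$ has constant signs.

For given $z_1,\dots,z_{j-1}$, it therefore suffices to let $z_j$ range over the midpoints of pairs of roots in $I$ of nonzero members of $\mathcal P_j$. Equal pairs are allowed, and $\pm1$ are among the roots. Label such a value by two members of the list and two root numbers. A label that names no value is assigned $z_j=0$. There are at most $n^C$ labels, and the set of labels does not depend on $Y$.

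Replace each quantifier by an AND or an OR over labels. Each sequence of labels determines a local point $z$. The final condition is the OR, over boxes, of the event that $z$ lies in the box and satisfies the sign conditions of that box. These events are local. ∎

**Lemma 10.** *Let $\mathcal E$ be an event computed by a circuit as in Lemma 9. Let $\mu=\bigotimes_i\mu_i$ and $\mu'=\bigotimes_i\mu_i'$ be probability measures with $|d\mu_i'/d\mu_i-1|\le\delta$ for all $i$. Then $|\mu'(\mathcal E)-\mu(\mathcal E)|\le\Lambda\delta$.*

*Proof.* Boppana (1997) proved the following. For a circuit of depth $D$ and size $N$ on independent fair bits, the expected number of bits whose flip changes the output is at most $(C\log N)^{D-1}$.

Let $Y$ have any product law, and let $Y^{(i)}$ be $Y$ with its $i$th block resampled. Generate $Y$ from two independent copies $Y^0,Y^1$ and fair bits $\omega_i$, by setting $Y_i=Y_i^{\omega_i}$. Flipping $\omega_i$ resamples $Y_i$. Given $Y^0$ and $Y^1$, each input is a function of at most $\Lambda$ bits, so it has a depth-two circuit of size $2^\Lambda$. The whole circuit in $\omega$ has bounded depth and size at most $2^\Lambda$. Hence
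$$
\sum_i\mathbb P\bigl(1_{\mathcal E}(Y)\ne1_{\mathcal E}(Y^{(i)})\bigr)\le\Lambda.
$$

We may assume $\delta\le1/2$. Let $Y$ have law $\mu^t=\bigotimes_i\mu_i^t$, where $\mu_i^t=(1-t)\mu_i+t\mu_i'$. The function $g_i=d(\mu_i'-\mu_i)/d\mu_i^t$ has mean zero and satisfies $|g_i|\le2\delta$. Since $Y^{(i)}$ is independent of $Y_i$,
$$
\Bigl|\frac d{dt}\mu^t(\mathcal E)\Bigr|=\Bigl|\sum_i\mathbb E\bigl[\bigl(1_{\mathcal E}(Y)-1_{\mathcal E}(Y^{(i)})\bigr)g_i(Y_i)\bigr]\Bigr|\le2\delta\Lambda .
$$
Integrate over $t\in[0,1]$. ∎

Call two laws *$\delta$-close* if, after a negligible change of each in total variation, their likelihood ratio is within $\delta$ of $1$.

For example, in dimension at most $J+1$, the laws $N(0,\mathrm{Id})$ and $N(u,V)$ are $\Lambda\delta$-close when $|u|+\|V-\mathrm{Id}\|_{\mathrm{op}}\le\delta\le1/\Lambda$. To see this, condition both on the ball of radius $L\sqrt J$ and compare their densities. Whenever we use this fact, the bound to be proved is trivial if $\delta>1/\Lambda$.

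**Lemma 11 (Comparison).** *Let $G$ be $F$ or $F^W$, and let $G'$ be another random function. Suppose that $\|G-\mathcal SY\|$ and $\|G'-\mathcal SY'\|$ are negligible. Suppose also that there is a random variable $\Theta$ for which the following hold conditionally on $\Theta$, outside an event of negligible probability:*

- *each of $Y$ and $Y'$ has independent blocks;*
- *the laws of $Y_i$ and $Y_i'$ are $\delta$-close for every $i$.*

*Then $|\mathbb P(G'\in A)-\mathbb P(G\in A)|\le\Lambda\delta+C/n$ for all $A\in\mathcal A_q$.*

*Proof.* Put $A^+=A\cup\{\Gamma<t_n\}$, which belongs to $\mathcal A_{q'}$. Up to negligible terms,
$$
\mathbb P(G'\in A)\le\mathbb P(\mathcal SY'\in A^+)\le\mathbb P(\mathcal SY\in A^+)+\Lambda\delta\le\mathbb P(G\in A)+\mathbb P(\Gamma(G)<2t_n)+\Lambda\delta .
$$
The first and last inequalities use (2) and the Lipschitz property of $\Gamma$. The middle one uses Lemmas 9 and 10 conditionally on $\Theta$. Now apply Lemma 8, and repeat the argument for the complement of $A$. ∎

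### 5.3. A local limit theorem with relative error

Let $P_i=P(\cdot\mid U_i)$ and $\psi=(\psi_1,\dots,\psi_J)$. By (P), the covariance $V_i$ of $\psi$ under $P_i$ has eigenvalues in $[c,C]$. For $X\sim P_i$, put
$$
\xi=V_i^{-1/2}\bigl(\psi(X)-\mathbb E\psi(X)\bigr).
$$
Then $\xi$ has mean zero and identity covariance, and $|\xi|\le\Lambda$. Let $\tau=e^{-L^2}$.

**Lemma 12.** *There is a constant $C_1$ with the following property. Let $(\log n)^{C_1}\le N\le n$. Let $\xi_1,\dots,\xi_N$ be independent copies of $\xi$, and let $\zeta\sim N(0,\mathrm{Id})$ be independent of them. Then the law of $\bar\xi=N^{-1/2}\sum_j\xi_j+\tau\zeta$ is $\Lambda N^{-1/2}$-close to $N(0,\mathrm{Id})$.*

*Proof.* Rescale $U_i$ to the unit cube. We first show that there is $\kappa\in[1/\Lambda,1/2]$ such that, under any law on the cube with density at least a given $c>0$,
$$
|\mathbb Ee^{\mathrm iu\cdot\xi}|\le1-\kappa\min(|u|^2,1).\tag{5}
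$$

The polynomial $g=u\cdot\xi$ has variance $|u|^2$ under $P_i$. Hence $\gamma=\max_j\sup|\partial_jg|$ is at least $|u|/d$. Markov's inequality for polynomials bounds its second derivatives by $2L^6\gamma$. So for some $j$ we have $\gamma/2\le|\partial_jg|\le\gamma$ on a subcube of side $\rho=1/(4dL^6)$. Changing variables along the $j$th coordinate gives
$$
\int\bigl(1-\cos(g-\theta)\bigr)\ge c\rho^d\min(\gamma^2\rho^2,1)\qquad\text{for every }\theta .
$$
This proves (5).

Let $\mathcal L(w)=\mathbb Ee^{w\cdot\bar\xi}$ for $w\in\mathbb C^J$, and fix $x$ with $|x|\le L\sqrt J$. By Fourier inversion after exponential tilting, the density of $\bar\xi$ at $x$ is
$$
(2\pi)^{-J}\int\mathcal L(x+\mathrm it)\,e^{-(x+\mathrm it)\cdot x}\,dt .
$$
Put $t_0=JL/\kappa$. For $|t|\le t_0$ and $w=x+\mathrm it$, Taylor's formula gives
$$
\mathcal L(w)=e^{w\cdot w/2}\bigl(1+O(\Lambda N^{-1/2})\bigr),
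$$
provided $C_1$ is large. On this range the integrand equals $e^{-|x|^2/2-|t|^2/2}(1+O(\Lambda N^{-1/2}))$.

For $|t|>t_0$, apply (5) to $P_i$ tilted by $e^{x\cdot\xi/\sqrt N}$, whose density is still bounded below. Since $\mathcal L(x)\le2e^{|x|^2/2}$, this part of the integral is at most
$$
2e^{-|x|^2/2}\Bigl(\int_{|t|>t_0}e^{-\kappa|t|^2}dt+e^{-\kappa N}(\sqrt{2\pi}/\tau)^J\Bigr).
$$
The first term in parentheses is at most $e^{-\kappa t_0^2/2}(2\pi/\kappa)^{J/2}$, which is negligible. It also bounds the omitted Gaussian tail. The second term is negligible when $C_1$ is large.

So on the ball $|x|\le L\sqrt J$, the density is the standard normal density times $1+O(\Lambda N^{-1/2})$. By Bernstein's inequality in each coordinate, both laws give negligible mass to the outside of this ball. ∎

### 5.4. Proofs of the main results

*Proof of Theorem 1.* We may assume that $nh^d$ exceeds a large power of $\log n$, since otherwise the bound is trivial. The cell counts are integers, so Lemma 12 cannot handle them. Instead we move their discrepancy from a Gaussian vector across cell boundaries, which leaves the estimator essentially unchanged.

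*Step 1: Coupling the counts.* Order the cubes along a path so that consecutive cubes touch and $U_M$ touches $\partial D_3$. Choose $x_i\in\overline U_i\cap\overline U_{i+1}$ for $i<M$, and $x_M\in\overline U_M\cap\partial D_3$. Let $N_i$ be the number of observations in $U_i$. Put
$$
Z_i=nP(U_i)+\sqrt n\,\mathbb B_P(U_i),\qquad\theta_i=\sum_{j\le i}(N_j-Z_j),\qquad\theta_0=0 .
$$
The counts have the law of the counts of $n$ uniform variables in consecutive intervals of lengths $P(U_i)$. By Theorem 3 of Komlós, Major and Tusnády (1975), they can be coupled with $(Z_i)$ so that
$$
\mathbb P\bigl(\max_i|\theta_i|>C\log n+t\bigr)\le Ce^{-ct}.
$$
Let $\Theta=(N_i,Z_i)_{i\le M}$. By this bound and Bernstein's inequality, outside an event of negligible probability,
$$
\max_i|\theta_i|\le L^2,\qquad\max_i|N_i-nP(U_i)|\le L\sqrt{nh^d}.\tag{6}
$$

*Step 2: Blocks for the estimator.* Given $\Theta$, draw $N_i$ points from $P_i$ in each cube, independently, and draw the remaining points outside $D_3$. Let $Y_i'$ be the moment vector of the points in $U_i$, with independent $N(0,\tau^2N_iV_i)$ noise added to its last $J$ coordinates. Then $\|\hat p_h-\mathcal SY'\|$ is negligible. The zeroth coordinate of $Y_i'$ is $N_i$. The other coordinates are
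$$
N_i\int\psi\,dP_i+\sqrt{N_i}\,V_i^{1/2}\bar\xi_i,\tag{7}
$$
where $\bar\xi_i$ is as in Lemma 12 with $N=N_i$.

*Step 3: Blocks for the Gaussian model.* The restriction of $nP+\sqrt n\,\mathbb B_P$ to $U_i$ can be written as $Z_iP_i+\sqrt{nP(U_i)}\,\mathbb B_{P_i}$. Here the bridges $\mathbb B_{P_i}$ are independent of each other and of $\Theta$. Put
$$
Y_i=m_i\Bigl(Z_iP_i+\sqrt{nP(U_i)}\,\mathbb B_{P_i}+\theta_i\delta_{x_i}-\theta_{i-1}\delta_{x_{i-1}}\Bigr).
$$
By (4), the contributions of the point masses to $\mathcal SY$ telescope, up to a negligible error, to $n^{-1}\theta_MK_h(\cdot-x_M)$. This term is negligible too. Hence $\|F-\mathcal SY\|$ is negligible.

The zeroth coordinate of $Y_i$ is $Z_i+\theta_i-\theta_{i-1}=N_i$, the same as that of $Y_i'$. The other coordinates have the form (7), with $\bar\xi_i$ replaced by a normal vector. Its covariance is $(nP(U_i)/N_i)\,\mathrm{Id}$, and its mean is
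$$
N_i^{-1/2}V_i^{-1/2}\int\psi\,d\bigl[\theta_i(\delta_{x_i}-P_i)-\theta_{i-1}(\delta_{x_{i-1}}-P_i)\bigr].
$$

*Step 4: Comparison.* On the event (6), this mean has norm at most $\Lambda/\sqrt{nh^d}$, and the covariance is within $\Lambda/\sqrt{nh^d}$ of the identity. By Lemma 12 and the comparison of normal laws above, the conditional laws of $Y_i$ and $Y_i'$ are $\Lambda/\sqrt{nh^d}$-close. Both comparisons are made on the same ball. The blocks are conditionally independent, so Lemma 11 completes the proof. ∎

*Proof of Corollary 2.* Part 1 and the semialgebraic case of part 2 are instances of Theorem 1. A general $R$ is within Hausdorff distance $n^{-a}/2$ of a set with at most $Cn^{ad}$ points. Apply Theorem 1 to that set and use the triangle inequality. ∎

*Proof of Theorem 3.* For part 1, partition $D_4\setminus D_3$ into sets $U_1',\dots,U_M'$ of equal volume. Then $P(U_i')\asymp P(U_i)\asymp h^d$. Let $\Theta=(\mathbb B_P(U_i\cup U_i'))_{i\le M}$, and put
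$$
Y_i=m_i\bigl((nP+\sqrt n\,\mathbb B_P)|_{U_i}\bigr),\qquad Y_i'=Y_i+m_i(n\nu|_{U_i}).
$$
Given $\Theta$, the $Y_i$ are independent normal vectors. For $g=\sum_{j=0}^Jw_j\psi_j$, the conditional variance of $w^TY_i$ is
$$
n\int_{U_i}g^2dP-\frac{n\bigl(\int_{U_i}g\,dP\bigr)^2}{P(U_i\cup U_i')}\ \ge\ \frac{nP(U_i')}{P(U_i\cup U_i')}\int_{U_i}g^2dP\ \ge\ c\,nh^d|w|^2 .
$$
By Bessel's inequality, $|Y_i'-Y_i|\le nh^d\|u\|_\infty$. So the conditional laws are $\Lambda\sqrt{nh^d}\|u\|_\infty$-close. Apply (4) and Lemma 11.

For part 2, write $\mathbb W_P=\mathbb B_P+\zeta P$, where $\zeta\sim N(0,1)$ is independent of $\mathbb B_P$. On the event $|\zeta|\le L$, apply part 1 conditionally on $\zeta$, with $\nu=\zeta P/\sqrt n$.

For part 3, Theorem 1 and part 2 reduce the problem to the white noise models of $P$ and $P'$. There the blocks are independent normal vectors, with covariances comparable to $nh^d\,\mathrm{Id}$. Their means and their covariances differ by at most $Cnh^d\|p-p'\|_\infty$. So their laws are $\Lambda\sqrt{nh^d}\|p-p'\|_\infty$-close, and Lemma 11 applies. ∎

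*Proof of Theorem 4.* On the event in (B), apply part 3 of Theorem 3 with $P'=\tilde P$. Note that $h^{d/2}\le r_n\sqrt{nh^d}$. ∎

*Proof of Corollary 5.* Work on the event of Theorem 4, whose complement has probability at most $1/n\le\varepsilon_n$. In part 1, $\hat t_\alpha$ is then at least the true $(1-\alpha-\varepsilon_n)$-quantile of $T(\hat p_h)$. This gives the claim.

For part 2, let $H$ be the distribution function of $\mathsf{Haus}(\hat R_h,R)$, and let $\hat H$ be the bootstrap distribution function. Approximating $R$ by a finite set, as above, gives
$$
H(t-\Delta)-\varepsilon_n\le\hat H(t)\le H(t+\Delta)+\varepsilon_n\qquad\text{for all }t.
$$
So $\hat t_\alpha+\Delta$ is at least the $(1-\alpha-\varepsilon_n)$-quantile of $H$, and $\hat t_\alpha-\Delta$ is at most its $(1-\alpha+\varepsilon_n)$-quantile. Both inequalities follow. ∎

*Proof of Proposition 6.* Put $N=nh^d$. The $j$th cumulant of $\eta_i(\hat p_h)$ is $N^{1-j/2}(8^{-d}\int K^j+o(1))$ for $j=2,3$. Expanding the logarithm of the characteristic function at $1$, with remainder $O(1/N)$, gives
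$$
\mathbb E\sin\eta_i(\hat p_h)=-(c+o(1))N^{-1/2},
$$
uniformly in $i$. By symmetry, $\mathbb E\sin\eta_i(F)=0$.

The difference of these expectations is at most the $L^1$ distance between the two distribution functions. By Bernstein's inequality, the part of that distance outside $[-L^2,L^2]$ is negligible. Taking $x_i=0$ proves part 1.

Here the number of grid points is $M\asymp h^{-d}$. Changing one observation changes $V(\hat p_h)$ by at most $C/(M\sqrt N)$. So the Efron–Stein inequality gives $\operatorname{Var}V(\hat p_h)\le Ch^d$. The covariance matrix of $(\eta_i(F))_i$ has bounded operator norm, so the Gaussian Poincaré inequality gives $\operatorname{Var}V(F)\le Ch^d$. If $nh^{2d}\to0$, both standard deviations are $o(N^{-1/2})$. This proves part 2.

For part 3, consider the bits
$$
1\bigl\{|\eta_i|\le n,\ \sin\eta_i>-1+2j/\lceil N\rceil\bigr\},\qquad i\le M,\ \ 1\le j\le\lceil N\rceil .
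$$
With probability tending to one, their average is $(1+V)/2+O(1/N)$. So in the two models the averages concentrate at values that differ by $c(\log n)^{-k/2}$.

For fixed $k$, circuits of bounded depth and polynomial size can distinguish proportions that differ by this amount [Ajtai and Ben-Or (1984)]. Unfold such a circuit into a tree, and index the children of each gate by subintervals of $I$. Each layer then becomes a quantifier. Each leaf states that $f(x_i)$ lies in a union of $O(n)$ intervals, and $d$ further quantifiers select the point $x_i$. The circuit therefore defines a set in $\mathcal A_q$, with $q$ depending only on $k$ and $d$. ∎
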